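\documentclass{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\title[Nonexistence of small coherent structures]
{Nonexistence of small coherent structures for weakly dispersive equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\newcommand{\epf}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{abstract}
We exhibit Hamiltonian dispersive equations on the circle which have no small coherent structures of any kind. The equations are $u_t+Lu+\partial_x[f(x,u)]=0$, for $u$ of mean zero, where $L$ has order less than one, as in the Whitham and fractional Korteweg-de Vries equations, and where $f=b(x)u^3+O(u^4)$ with $b$ changing sign. The origin is an elliptic equilibrium with simple frequencies and definite energy. We prove that for generic $f$, smooth or analytic, every nonzero solution of small initial size $\varepsilon$ grows to size $1/\varepsilon$ in a fixed Sobolev norm. In particular, there are no small periodic solutions of any period and no small invariant tori of any dimension. For a class of generalized short pulse equations we remove the restriction on amplitude: the slope of every nonzero smooth solution is unbounded. The proof shows that the linearization about a hypothetical bounded solution is a semi-Fredholm operator of index $-\infty$.
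\end{abstract}

\maketitle

\section{Introduction}

On the real line, the small localized solutions of many dispersive equations decay. This remains true for rather weak dispersion; see \cite{sautWang} for the fractional Korteweg-de Vries (KdV) equation with cubic nonlinearity and \cite{okamoto} for the short pulse equation. On a periodic interval, conservation of energy rules out decay. Ambrose and Wright \cite{AW} observed that one consequence of decay, the absence of small coherent structures, still makes sense there, and they proposed it as a periodic substitute for scattering. They proved, for the KdV and Kawahara equations among others, that for almost every temporal period there is an amplitude below which no nontrivial mean-zero solution has that period. For those equations the amplitude must depend on the period, since there are small traveling waves. It remains to ask whether a Hamiltonian dispersive equation on a periodic interval can be entirely free of small coherent structures.

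The existence theory suggests that it cannot. In finite dimensions, an equilibrium with definite energy is stable, and all nearby energy levels carry periodic orbits, by the theorems of Lyapunov and Weinstein \cite{weinstein}. Beginning with Kuksin \cite{kuksin} and Craig and Wayne \cite{craigWayne}, small divisor methods have produced Cantor families of periodic and quasi-periodic solutions for a wide range of equations in one space dimension. These include quasilinear perturbations of KdV \cite{BBM}, and gravity water waves \cite{IPT}, \cite{BBHM}, for which the dispersion has order only $1/2$. More recently, infinite-dimensional tori have been found for Schr\"odinger equations without external parameters \cite{BGR}, \cite{bernierProcesi}.

We show that the answer is nevertheless yes. We study mean-zero solutions of
\begin{equation}\label{main}
\partial_tu+Lu+\partial_x[f(x,u)]=0,\qquad x\in\T=\R/2\pi\mathbb{Z},
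\end{equation}
where $L$ has symbol $i\omega(k)$. For $k>0$ one may take $\omega(k)=k^\alpha$, with $\alpha<1$ and $\alpha\ne0$, or Whitham's symbol $\omega(k)=\sqrt{k\tanh k}$. Suppose that $f=b(x)u^3+O(u^4)$, where $b$ changes sign and has simple zeros. Our main result, Theorem \ref{smallTheorem}, is that for generic such $f$, for a fixed $s$, and for all small $\varepsilon$,
\begin{equation}\label{introResult}
0<\|u(0)\|_{L^2}\le\varepsilon\quad\Longrightarrow\quad\sup_{0\le t<T^*}\|u(t)\|_{H^s}>\frac1\varepsilon .
\end{equation}
Here $T^*\le\infty$ is the lifespan. Thus no nonzero solution stays in a small ball of $H^s$, whether it be periodic, quasi-periodic, almost periodic or chaotic. The word ``generic'' may be understood in the sense of category or of measure, and among smooth or among entire fluxes. For example, (\ref{introResult}) holds almost surely for
\begin{equation}\label{randomFlux}
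f(x,u)=u^3\sin x+u^4S(x,u),\qquad S=\sum_{n,k\ge0}\frac{\alpha_{nk}\cos kx+\beta_{nk}\sin kx}{n!\,k!}\,u^n,
\end{equation}
if the $\alpha_{nk}$ and $\beta_{nk}$ are independent and uniformly distributed in $[-1,1]$. By contrast, every Galerkin truncation of these equations is stable at the origin and has periodic orbits on all nearby energy levels. For $L=\pm\partial_x^{-1}$ and a class of fluxes vanishing to fifth order, we prove a global statement in Theorem \ref{pulseTheorem}: generically, every nonzero smooth solution, of any size, has unbounded slope.

We know of no earlier example of this behavior for a dispersive equation with discrete spectrum. Without dispersion, the absence of periodic vibrations is classical \cite{lax}, \cite{kellerTing}. With continuous spectrum, there are convex Hamiltonians on Hilbert space which have no periodic orbits \cite{AM}, and there are generic nonexistence theorems for breathers \cite{sigal}, \cite{GGSZ}. The conclusion (\ref{introResult}) may also be compared with results on growth of Sobolev norms. Such growth is known for specially constructed data \cite{CKSTT}, \cite{chen} and, for the Szeg\H{o} equation, for generic data \cite{GG}. Wave breaking for weakly dispersive equations is known for sufficiently steep data \cite{hur}, \cite{KSW}. The closest works are those of Maspero and Murgante \cite{MM} and of Langella, Maspero, Murgante and Terracina \cite{LMMT}. They discovered that, when the dispersion is sublinear, an effective transport velocity which changes sign can produce a large growth of norms from suitably prepared small data. The same mechanism is at work here. The new difficulty is to show that no solution escapes it.

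Our argument is as follows. High frequencies travel along the characteristics of the velocity $V=f_u(x,u)$. Suppose that each characteristic is compressed against its neighbors, either in the future or in the past. Then a solution which is bounded for all time is smooth, and its high modes are determined by finitely many low modes. If some characteristics are compressed in both time directions, then the high modes which they carry are determined twice, once from the future and once from the past. This imposes infinitely many conditions on finitely many unknowns, and a generic flux violates them. In Section \ref{section:general} we turn this into a general theorem, which requires no smallness.

Several of the ingredients have a history. Our compression condition is modeled on Ma\~n\'e's quasi-Anosov condition \cite{mane}. The linear estimates are elementary, nonautonomous versions of the radial point estimates of Melrose \cite{melrose} and Vasy \cite{vasy}; compare the analysis of internal wave attractors in \cite{CSR}, \cite{DZ}. The final counting argument is in the spirit of the determining modes of Foias and Prodi \cite{FP} and of the Sard-Smale theorem \cite{smale}. We give direct proofs of everything we use, apart from standard existence theory.

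In Section \ref{section:small} we verify the hypotheses of the general theorem for every small solution. It is here that dispersion is needed, since it prevents a solution from remaining near zero at any one point. Section \ref{section:pulse} treats the short pulse equation, and Section \ref{section:discussion} describes what remains open.

\section{Nonexistence of bounded solutions}\label{section:general}

All functions are real-valued, and $f\in C^\infty(\T\times\R)$. This space carries the topology of locally uniform convergence of all derivatives. We write $\|\cdot\|_s$ for the norm of $H^s(\T)$, and $\Pi_N$ for the projection onto the modes $|k|\le N$. The symbol $\omega:\mathbb{Z}\to\R$ is odd, and we always assume that the dispersion is weak, in the following sense.

\medskip
\noindent{\bf(H1)} There are $\delta\in(0,1]$ and $C>0$ such that for all $k,l\in\mathbb{Z}$,
$$|\omega(k)-\omega(l)|\le C|k-l|(1+|k|+|l|)^{-\delta}.$$

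Since $L$ is skew-adjoint and commutes with $\partial_x$, it drops out of the energy estimates, and the classical local theory for quasilinear hyperbolic equations \cite{kato} carries over to (\ref{main}). Data in $H^s$, $s\ge2$, give a unique maximal solution in $C([0,T^*);H^s)$, and $T^*=\infty$ if $u$ and $u_x$ remain bounded. By the Arzel\`a-Ascoli theorem, a family of solutions which is bounded in $H^s$ is precompact in $H^{s-1}$, locally uniformly in time.

By a \emph{bounded solution} we mean a solution defined for all $t\in\R$ with $\sup_t\|u(t)\|_4<\infty$. Its \emph{velocity} is $V(t,x)=f_u(x,u(t,x))$. The functions $u$ and $V$ are $C^1$, and the first three spatial derivatives of $V$ are bounded and continuous. The characteristics $X$ and their Jacobian $J$ are defined by
$$\partial_\tau X(\tau;t,x)=V(\tau,X(\tau;t,x)),\qquad X(t;t,x)=x,$$
$$J(\tau;t,x)=\partial_xX(\tau;t,x)=\exp\int_t^\tau V_x(\tau',X(\tau';t,x))\,d\tau'.$$
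We say that $V$ is \emph{$T$-compressive} if
\begin{equation}\label{compressive}
\min\{J(t+T;t,x),\ J(t-T;t,x)\}\le\tfrac14\qquad\text{for all }(t,x)\in\R\times\T.
\end{equation}

\subsection{The linear estimate: transport of high frequencies}

Let $V$ have the regularity just described. For $\nu\ge1$ we set
$$P_\nu z=z_t+Lz+Vz_x+\nu V_xz.$$
The linearization of (\ref{main}) is $P=P_1$. By energy estimates, duality and interpolation, the propagator $U(t,\tau)$ of $P_\nu$ is bounded on $H^\sigma$ for $|\sigma|\le1$, uniformly for bounded $|t-\tau|$.

\begin{lemma}\label{transportLemma}
Let $t\in\R$ and $T>0$, and let $\chi\in C^2(\T)$ satisfy $0\le\chi\le1$. Define $a$ by
$$a(\tau,X(\tau;t,x))=\chi(x)J(\tau;t,x)^{2\nu-1}.$$
If $z\in C(\R;L^2)$ and $P_\nu z\in L^1_\loc(\R;L^2)$, then for $t-T\le t_1\le t_2\le t+T$,
$$\left|\left[\int_\T az^2\,dx\right]_{t_1}^{t_2}\right|\le\int_{t_1}^{t_2}\|z\|_0\big(C\|z\|_{-\delta}+2\|aP_\nu z\|_0\big)\,d\tau .$$
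The constant depends only on $L$, $\nu$, $T$, $\|\chi\|_{C^2}$ and $\sup_\tau\|V(\tau)\|_{C^3}$.
\end{lemma}

\pf The weight satisfies $a_\tau+Va_x=(2\nu-1)V_xa$, and it is bounded in $C^2(\T)$ for $|\tau-t|\le T$. Integration by parts, justified by Friedrichs mollifiers, gives
$$\frac{d}{d\tau}\int az^2\,dx=\int z\,[L,a]z\,dx+2\int az\,P_\nu z\,dx.$$
By {\bf(H1)}, the $k^{\rm th}$ Fourier coefficient of $[L,a]z$ is bounded by
$$C\sum_l|k-l|\,|\hat a(k-l)|\,(1+|l|)^{-\delta}|\hat z(l)|.$$
Young's inequality now gives $\|[L,a]z\|_0\le C\|a\|_2\|z\|_{-\delta}$.\epf

Suppose that $V$ is $T$-compressive. Fix a smooth function $\psi_0$ with values in $[0,1]$, equal to one on $(-\infty,1/3]$ and to zero on $[1/2,\infty)$. Let
$$\chi_+(t,x)=\psi_0(J(t+T;t,x)),\qquad\chi_-=1-\chi_+ .$$
These functions are bounded in $C^2(\T)$ uniformly in $t$. By (\ref{compressive}), $J(t\pm T;t,x)\le1/2$ on the support of $\chi_\pm$. Lemma \ref{transportLemma} therefore yields
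\begin{equation}\label{basic}
\int\chi_\pm z(t)^2\,dx\le2^{1-2\nu}\|z(t\pm T)\|_0^2+C\int_{t-T}^{t+T}\|z\|_0\big(\|z\|_{-\delta}+\|P_\nu z\|_0\big)\,d\tau .
\end{equation}

Our first use of (\ref{basic}) is to prove smoothness. We need the identity
\begin{equation}\label{chain}
\partial_x^{m+1}[f(x,u)]=V\partial_x^{m+1}u+(m+1)V_x\partial_x^mu+R_m,\qquad m\ge2,
\end{equation}
where $R_m$ is a polynomial in $\partial_xu,\dots,\partial_x^{m-1}u$ whose coefficients are derivatives of $f$ evaluated at $(x,u)$. It is checked directly for $m=2$, and follows in general by induction.

\begin{lemma}\label{smoothLemma}
Let $u$ be a bounded solution with $\sup_t\|u\|_4\le R$ and with $T$-compressive velocity. Then $\sup_t\|u\|_m\le C_m$ for every $m$. The constant depends only on $L$, $m$, $R$, $T$, and bounds for finitely many derivatives of $f$ on a compact set determined by $R$.
\end{lemma}

\pf Assume the bound for some $m\ge4$, and let $z=\partial_x^mu$. By (\ref{chain}), $P_{m+1}z=-R_m$, and this is bounded in $H^1$ uniformly in time. Let $U$ be the propagator of $P_{m+1}$.

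Let $\sigma\in\{0,1\}$, let $y\in H^\sigma$ satisfy $\Pi_Ny=0$, and put $\zeta(\tau)=U(\tau,t\pm T)y$. For $|\tau-t|\le T$ we have $\|\zeta(\tau)\|_{\sigma-\delta}\le CN^{-\delta}\|y\|_\sigma$. If $\sigma=0$, we apply (\ref{basic}) to $\zeta$. If $\sigma=1$, we apply it to $\zeta_x$, which satisfies $P_{m+2}\zeta_x=-(m+1)V_{xx}\zeta$. In both cases,
$$\|\chi_\pm U(t,t\pm T)y\|_\sigma\le(2^{-m}+CN^{-\delta/2})\|y\|_\sigma .$$
Hence, for large $N$, the operator
$$(\mathcal{K}y)(t)=\sum_\pm\chi_\pm(t)\,U(t,t\pm T)(I-\Pi_N)y(t\pm T)$$
has norm at most $1/2$ on the bounded functions from $\R$ to $H^\sigma$, for both values of $\sigma$. Since $\chi_++\chi_-=1$, the Duhamel formula gives $z=\mathcal{K}z+r$, where
$$r(t)=\sum_\pm\chi_\pm(t)\left(U(t,t\pm T)\Pi_Nz(t\pm T)-\int_{t\pm T}^tU(t,\tau)R_m(\tau)\,d\tau\right).$$
The function $r$ is bounded in $H^1$. So is $z=\sum_{n\ge0}\mathcal{K}^nr$, and this is the bound for $m+1$.\epf

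\subsection{The linear estimate: weighted spaces}

We now assume that $V$ is $T$-compressive and that each of its spatial derivatives is bounded. We choose $\gamma$, and then an integer $m\ge4$, so that
\begin{equation}\label{choice}
\gamma\ge\|V_x\|_{L^\infty},\qquad\gamma>0,\qquad2^{-m}e^{\gamma T}\le\tfrac12 .
\end{equation}
Let $\cX\subset C(\R;L^2)$ and $\cY$ be the Banach spaces with norms
$$\|w\|_\cX=\sup_te^{-\gamma|t|}\|w(t)\|_m,\qquad\|g\|_\cY=\int_\R e^{-\gamma|t|}\|g(t)\|_m\,dt .$$
We regard $P$ as an operator into $\cY$, with domain $\mathcal{D}=\{w\in\cX:Pw\in\cY\}$.

\begin{lemma}\label{weightedLemma}
For all $w\in\mathcal{D}$,
\begin{equation}\label{apriori}
\|w\|_\cX\le C\big(\|Pw\|_\cY+\|w(0)\|_0\big).
\end{equation}
The constant depends only on $L$, $T$, $\gamma$, $m$ and $\sup_t\|V(t)\|_{C^{m+1}}$.
\end{lemma}

\pf Let $M_\sigma=\sup_te^{-\gamma|t|}\|w(t)\|_\sigma$. By the Leibniz rule,
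\begin{equation}\label{leibniz}
\|P_{m+1}\partial_x^mw-\partial_x^mPw\|_0\le C\|w\|_{m-1}.
\end{equation}
We add the two inequalities (\ref{basic}) for $z=\partial_x^mw$ and $\nu=m+1$, and find
$$M_m^2\le2^{-2m}e^{2\gamma T}M_m^2+CM_m\big(M_{m-\delta}+\|Pw\|_\cY\big).$$
By (\ref{choice}) and interpolation, $M_m\le C(M_0+\|Pw\|_\cY)$. Finally, the identity
$$\frac{d}{dt}\|w\|_0^2=-\int V_xw^2\,dx+2\int w\,Pw\,dx$$
and the choice of $\gamma$ give $M_0\le\|w(0)\|_0+\|Pw\|_\cY$.\epf

We will combine (\ref{apriori}) with the following compactness property.

\medskip
\noindent{\bf(C)} Let $P^{(j)}$ be the operator $P$ with velocity $V_j$, where $V_j\to V$ and $\partial_xV_j\to V_x$ locally uniformly. Suppose that $w_j$ is bounded in $\cX$ and that $P^{(j)}w_j\to g$ in $L^1_\loc(\R;L^2)$. Then a subsequence of $w_j$ converges in $L^2$, locally uniformly in time, to some $w\in\cX$ with $Pw=g$.
\medskip

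Indeed, $Pw_j\to g$ as well, and a subsequence of $w_j(0)$ converges in $L^2$ by Rellich's theorem. The $L^2$ energy estimate shows that this subsequence is Cauchy on bounded time intervals.

\begin{cor}\label{fredholmCor}
The kernel of $P$ is finite-dimensional. If $\mathcal{F}\subset\cY$ is a finite-dimensional subspace, then $P\mathcal{D}+\mathcal{F}$ is closed. Moreover, suppose that $g_N\in P\mathcal{D}+\mathcal{F}$ is bounded in $\cY$ and tends to zero in $L^1_\loc(\R;L^2)$. Then $g_N=Pw_N+r_N$, where $r_N\to0$ in $\cY$, $w_N$ is bounded in $\cX$, and $w_N\to0$ in $H^{m-\delta}$ locally uniformly in time.
\end{cor}

\pf Choose a Euclidean norm on $\mathcal{F}$. On $\mathcal{D}\times\mathcal{F}$, consider the map $(w,r)\mapsto Pw+r$ and the quadratic form $|(w,r)|^2=\|w(0)\|_0^2+|r|^2$. By (\ref{apriori}) and {\bf(C)}, this form defines a norm on the kernel $\mathcal{N}$ of the map, with compact unit ball. So $\mathcal{N}$ is finite-dimensional, and every element of the range has a preimage orthogonal to $\mathcal{N}$.

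Let $(w_N,r_N)$ be such a preimage of $g_N$. If $|(w_N,r_N)|$ were bounded below along a subsequence, we could divide by it and apply (\ref{apriori}) and {\bf(C)}. The limit would be a unit vector of $\mathcal{N}$ orthogonal to $\mathcal{N}$. Therefore $|(w_N,r_N)|\to0$. The last assertion of the corollary now follows from (\ref{apriori}), the $L^2$ estimate and interpolation.

The same argument shows that $|(w,r)|\le C\|Pw+r\|_\cY$ for all pairs orthogonal to $\mathcal{N}$. Together with (\ref{apriori}), this implies that the range is closed.\epf

\subsection{The range of the linearized operator}

We next show that many variations of the flux lie outside the range of $P$. For this we need characteristics which are compressed in both time directions. We call an open arc $I\subset\T$ a \emph{gate} for a bounded solution $u$ if the following conditions hold.

\medskip
\noindent{\bf(G1)} For one choice of sign, $\pm V\ge0$ on $\R\times I$, with strict inequality where $u\ne0$, and $\pm V\le0$ on $\R\times\{x_1\}$ for some $x_1\notin I$.

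\smallskip
\noindent{\bf(G2)} There are $C,c>0$ such that $J(\tau;t,x)\le Ce^{-c|\tau-t|}$ for all $t,\tau\in\R$ and $x\in I$.

\smallskip
\noindent{\bf(G3)} The derivative $u_t$ does not vanish identically on $\R\times I$.
\medskip

Given a real-analytic function $\varphi\not\equiv0$ on $\T\times\R$, let $\cP_\varphi$ be the space of products of $\varphi$ with polynomials in $\cos x$, $\sin x$ and $u$.

\begin{proposition}\label{rangeProp}
Let $u$ be a bounded solution which has a gate and a $T$-compressive velocity. Let $\gamma$ and $m$ satisfy (\ref{choice}) and $(2m+1)c>2\gamma$, with $c$ as in {\bf(G2)}. Then the functions $\partial_x[h(x,u)]$, $h\in\cP_\varphi$, span an infinite-dimensional subspace of $\cY/P\mathcal{D}$.
\end{proposition}

\pf Suppose instead that they all lie in $P\mathcal{D}+\mathcal{F}$, with $\mathcal{F}$ finite-dimensional. This space is closed, and $u$ is bounded in every Sobolev space by Lemma \ref{smoothLemma}. Polynomials in $\cos x$, $\sin x$ and $u$ are dense in $C^\infty(\T\times\R)$. It follows that $\partial_x[h(x,u)]\in P\mathcal{D}+\mathcal{F}$ for every smooth $h$ with compact support in $\{\varphi\ne0\}$. We will contradict this by letting $h$ concentrate at a point. We take the upper sign in {\bf(G1)}, the other case being symmetric.

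\emph{Step 1: the forcing.} The map $(t,x)\mapsto(x,u(t,x))$ is open on the part of $\R\times I$ where $u_t\ne0$. By {\bf(G3)}, the image of this part contains an open rectangle $I'\times I''$ such that $0\notin I''$ and $\varphi\neq0$ on the rectangle. Fix $x_*\in I'$, and let $\mu$ be the image of the measure $e^{-\gamma|t|}dt$ under $t\mapsto u(t,x_*)$. By Lebesgue's differentiation theorem, we may choose $y_*\in I''$ such that
\begin{equation}\label{density}
\mu([y_*-r,y_*+r])\le Cr\qquad\text{for all }r>0 .
\end{equation}
There is a time $t_*$ with $u(t_*,x_*)=y_*$ and $u_t(t_*,x_*)\ne0$. We translate coordinates so that $(t_*,x_*)=(0,0)$, which replaces our norms by equivalent ones. By {\bf(G1)}, $v_*=V(0,0)$ is positive.

Choose $\zeta\in C_c^\infty((-1,1)^2)$ with $\zeta\ge0$ and $\zeta(0,0)>0$. For large $N$, let
$$h_N(x,y)=N^{\frac12-m}\zeta\big(Nx,N(y-y_*)\big),\qquad g_N=\partial_x[h_N(x,u)].$$
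On the support of $g_N$ we have
\begin{equation}\label{support}
|x|\le1/N,\qquad|u(t,0)-y_*|\le C/N .
\end{equation}
Also, $\|g_N(t)\|_j\le CN^{1+j-m}$ for $0\le j\le m$. By (\ref{density}), $g_N$ is bounded in $\cY$ and tends to zero in $L^1_\loc(\R;L^2)$. Let $w_N$ be given by Corollary \ref{fredholmCor}, and let $z_N=\partial_x^mw_N$. Then $\|z_N(t)\|_0\le Ce^{\gamma|t|}$, and $z_N\to0$ in $H^{-\delta}$ locally uniformly in time. By (\ref{leibniz}),
\begin{equation}\label{zEquation}
P_{m+1}z_N-\partial_x^mg_N\to0\qquad\text{in }L^1_\loc(\R;L^2).
\end{equation}

\emph{Step 2: $z_N$ is small just before and just after time zero.} Choose $t_1>0$ so small that $|u(t,0)-y_*|\ge c_1|t|$ for $|t|\le t_1$, with $c_1>0$, and so that the points $X(\pm t_1;0,0)$ lie in $I$ and have the signs $\pm$. For small $\varrho>0$, the same is true of $X(\pm t_1;0,x)$ for all $|x|\le\varrho$. By {\bf(G1)}, as time increases, a characteristic cannot cross a point of $I$ to the left, and it cannot cross $x_1$ to the right. Hence the characteristics $X(\tau;0,x)$ with $|x|\le\varrho$ stay a fixed distance away from $0\in\T$ for all $|\tau|\ge t_1$. In view of (\ref{support}), there is a constant $A$ such that, for large $N$, they meet the support of $g_N$ only when $|\tau|<A/N$.

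Let $\chi$ be a cutoff supported in $|x|\le\varrho$ and equal to one for $|x|\le\varrho/2$. Let $a$ be the weight of Lemma \ref{transportLemma}, with $t=0$ and $\nu=m+1$. Then $a\,\partial_x^mg_N=0$ for $|\tau|\ge A/N$. We fix $T'>0$ and apply that lemma between the times $\pm A/N$ and $\pm T'$. Using (\ref{zEquation}) and {\bf(G2)}, we find
$$\limsup_{N\to\infty}\int(az_N^2)(\pm A/N,x)\,dx\le Ce^{-(2m+1)cT'}e^{2\gamma T'},$$
with $C$ independent of $T'$. We let $T'\to\infty$. Since $a\ge1/2$ for $|x|\le\varrho/4$ and small $|\tau|$, we obtain
\begin{equation}\label{ends}
\|z_N(\pm A/N)\|_{L^2(-\varrho/4,\varrho/4)}\to0 .
\end{equation}

\emph{Step 3: $z_N$ changes by a definite amount in between.} For $\psi\in C_c^\infty(\R)$ and $|t|\le A/N$, let $\psi_N(t,x)=N^{1/2}\psi(N(x-v_*t))$. On the support of $\psi_N$ we have $|V-v_*|\le C/N$. Also, $\|L\psi_N\|_0\le CN^{1-\delta}$ by {\bf(H1)}. The formal adjoint of $P_{m+1}$ therefore satisfies $\|P_{m+1}^*\psi_N\|_0\le CN^{1-\delta}$. We pair (\ref{zEquation}) with $\psi_N$ over the time interval $|t|\le A/N$ and integrate by parts. The boundary terms tend to zero by (\ref{ends}), and the remaining integral containing $z_N$ is $O(N^{-\delta})$. Thus
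$$\int_{-A/N}^{A/N}\int_\T h_N(x,u)\,\partial_x^{m+1}\psi_N\,dx\,dt\to0 .$$
In the variables $\tau=Nt$ and $\xi=N(x-v_*t)$, all powers of $N$ cancel. The left-hand side converges to $\int_\R\Theta\,\psi^{(m+1)}d\xi$, where
$$\Theta(\xi)=\int_{-A}^A\zeta\big(\xi+v_*\tau,\ u_t(0,0)\tau+u_x(0,0)(\xi+v_*\tau)\big)\,d\tau .$$
Since $\psi$ is arbitrary, $\Theta$ is a polynomial. But $\Theta$ has compact support and $\Theta(0)>0$, which is a contradiction.\epf

\subsection{The general theorem}

We call a set $\cZ\subset C^\infty(\T\times\R)$ \emph{negligible} if, for every real-analytic $\varphi\not\equiv0$, it can be covered by countably many closed sets $\cZ_i$ with the following property: there is a finite-dimensional subspace $E_i\subset\cP_\varphi$ such that, for every $f$, the set $\{h\in E_i:f+h\in\cZ_i\}$ has Lebesgue measure zero.

This implies smallness in the usual senses. Let $\cZ$ be negligible, and fix any smooth $f_0$. First, let $\mathcal{E}$ be a Fr\'echet space which contains some $\cP_\varphi$ and is continuously embedded in $C^\infty(\T\times\R)$. The sets $\{h\in\mathcal{E}:f_0+h\in\cZ_i\}$ are closed and have empty interior. Hence $f_0+h\notin\cZ$ for a residual set of $h\in\mathcal{E}$, which is also prevalent in the sense of \cite{HSY}. One may take for $\mathcal{E}$ the smooth functions, or the entire functions, which are divisible by a given power of $u$. Second, let $(h_j)$ be a basis of some $\cP_\varphi$, and let $c_j$ be independent random variables with densities, such that $\sum c_jh_j$ converges in $C^\infty$ almost surely. Each $E_i$ lies in the span of finitely many $h_j$, so Fubini's theorem shows that $f_0+\sum c_jh_j\notin\cZ$ almost surely.

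\begin{theorem}\label{generalTheorem}
Let $L$ satisfy {\bf(H1)}. Let $\cZ_L$ be the set of fluxes $f$ for which (\ref{main}) has a bounded solution which has a gate and whose velocity is $T$-compressive for some integer $T\geq1$. Then $\cZ_L$ is negligible.
\end{theorem}

\pf Fix $\varphi$ and positive integers $R$ and $T$. Let $\Sigma$ be the set of pairs $(f,u)$ in which $u$ is a bounded solution for the flux $f$, with $\sup_t\|u\|_4\le R$ and with $T$-compressive velocity. We give $\Sigma$ the topology of $C^\infty(\T\times\R)\times C(\R;H^3)$, with locally uniform convergence in time, so that it is separable and metrizable. If $(f_j,u_j)\in\Sigma$ and $f_j$ converges, then a subsequence of $u_j$ converges, and the limiting pair lies in $\Sigma$. Consequently, the projection $\pi(f,u)=f$ maps closed sets to closed sets.

Let $(f_*,u_*)\in\Sigma$ be such that $u_*$ has a gate. Choose $\gamma_0\ge1$ so that $|\partial_x[f_u(x,v)]|\le\gamma_0$ whenever $\|v\|_4\le R$ and $f$ is near $f_*$. Let $\gamma=2\gamma_0$, choose $m$ as in Proposition \ref{rangeProp}, and let $P$ be the linearization at $(f_*,u_*)$. By Corollary \ref{fredholmCor}, there is an integer $n$ such that $w\mapsto\Pi_nw(0)$ is injective on $\ker P$. By Proposition \ref{rangeProp}, there is a subspace $E\subset\cP_\varphi$ of dimension $2n+2$ such that
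\begin{equation}\label{transversal}
\partial_x[h(x,u_*)]\notin P\mathcal{D}\qquad\text{for all }h\in E\setminus\{0\}.
\end{equation}
Fix a norm $|\cdot|$ on $E$. We claim that $(f_*,u_*)$ has a closed neighborhood $\mathcal{U}$ in $\Sigma$ such that
\begin{equation}\label{lipschitz}
|h|\le\|\Pi_n(u'(0)-u(0))\|_0\quad\text{whenever }(f,u),(f+h,u')\in\mathcal{U}\text{ and }h\in E .
\end{equation}

If not, there are sequences $(f_j,u_j)$ and $(f_j+h_j,u_j')$ which converge to $(f_*,u_*)$ and violate this inequality. Let $w_j=u_j'-u_j$ and $d_j=\|w_j(0)\|_0+|h_j|$, so that $0<d_j\to0$. Subtracting the equations gives
$$\partial_tw_j+Lw_j+\partial_x(\bar V_jw_j)=-\partial_x[h_j(x,u_j')],\qquad\bar V_j=\int_0^1\partial_uf_j(x,u_j+\vartheta w_j)\,d\vartheta .$$
Since $|\partial_x\bar V_j|\le\gamma_0$, we have $\|w_j(t)\|_0\le Cd_je^{\gamma_0|t|}$. By Lemma \ref{smoothLemma}, $u_j$ and $u_j'$ are bounded in $H^{4m+4}$, uniformly in $j$ and $t$. Interpolating, we find
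$$\|w_j(t)\|_{m+1}^2\le Cd_j^{3/2}e^{3\gamma_0|t|/2}.$$
If $P^{(j)}$ denotes the linearization at $(f_j,u_j)$, then Taylor's formula gives
$$P^{(j)}w_j=-\partial_x[h_j(x,u_j')]-\partial_xQ_j,\qquad\|Q_j\|_{m+1}\le C\|w_j\|_{m+1}^2 .$$
Because $\gamma=2\gamma_0$, it follows that $\|\partial_xQ_j\|_\cY\le Cd_j^{3/2}$. Lemma \ref{weightedLemma} applies to $P^{(j)}$ with a uniform constant, so $w_j/d_j$ is bounded in $\cX$. By {\bf(C)}, a subsequence of $(w_j,h_j)/d_j$ converges to a pair $(w,h)\in\cX\times E$ with
$$Pw=-\partial_x[h(x,u_*)],\qquad\|w(0)\|_0+|h|=1,\qquad\|\Pi_nw(0)\|_0\le|h| .$$
Now (\ref{transversal}) forces $h=0$. Then $w\in\ker P$ and $\Pi_nw(0)=0$, so $w=0$ also. This contradiction proves (\ref{lipschitz}).

For any $f$, (\ref{lipschitz}) shows that $\{h\in E:f+h\in\pi(\mathcal{U})\}$ is a Lipschitz image of a subset of the range of $\Pi_n$. That range has dimension $2n+1$, so the set has measure zero in $E$. Furthermore, $\pi(\mathcal{U})$ is closed. By separability, countably many neighborhoods $\mathcal{U}$ cover all the points of $\Sigma$ which have a gate. We finish by taking the union over $R$ and $T$.\epf

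\section{Application to small solutions with a sign-changing flux}\label{section:small}

From now on, solutions have mean zero; the evolution preserves this property. We say that $b\in C^\infty(\T)$ is \emph{alternating} if it has at least one zero and all its zeros are simple. Alternating functions are open and dense among the functions which change sign. We call a zero of $b$ a source if $b'>0$ there, and a sink if $b'<0$. In this section we assume the following.

\medskip
\noindent{\bf(H2)} The numbers $\omega(k)$, $k>0$, all have the same sign, and there are $c>0$ and an integer $d\ge1$ such that
$$|\omega(k)-\omega(l)|\ge c(1+|k|)^{-d}(1+|l|)^{-d}\qquad\text{for all integers }k\ne l .$$

\noindent{\bf(H3)} The flux is $f(x,u)=u^pq(x,u)$, where $p\ge3$ is odd, $q$ is smooth, and $b=q(\cdot,0)$ is alternating.
\medskip

The mean value theorem shows that {\bf(H1)} and {\bf(H2)} hold when $\omega(k)=k^\alpha$ for $k>0$, provided $\alpha<1$ and $\alpha\ne0$. They also hold for the Whitham symbol $\sqrt{k\tanh k}$ and for the Fornberg-Whitham symbol $k/(1+k^2)$.

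\subsection{The characteristic flow}

Our velocities will be close to nonnegative multiples of $b$. The multiplier may vanish often, but it is enough that it be positive on average.

\begin{lemma}\label{flowLemma}
Let $b$ be alternating and let $r>0$. There is $\eta>0$ with the following property. Let $V=bG+e$, where $G\ge0$, and where $G$, $G_x$, $e$ and $e_x$ are bounded and continuous on $\R\times\T$. Suppose that, for some $\rho,T_0>0$,
\begin{equation}\label{observe}
\int_t^{t+T_0}G(\tau,x)\,d\tau\ge\rho T_0\qquad\text{for all }(t,x).
\end{equation}
Let $\Gamma=\|G_x\|_{L^\infty}$, $\epsilon=\|e\|_{L^\infty}+\|e_x\|_{L^\infty}$ and $\rho'=\rho/(2+2T_0\Gamma\|b\|_{L^\infty})$, and suppose that
\begin{equation}\label{smallError}
\epsilon\,(T_0+1/\rho')(1+\Gamma/\rho')\le\eta .
\end{equation}
Then there are $C,c>0$ such that $J(\tau;t,x)\le Ce^{-c|\tau-t|}$ in each of two cases: when $\tau\ge t$ and $x$ is at distance at least $r$ from the sources, and when $\tau\le t$ and $x$ is at distance at least $r$ from the sinks. Moreover, $V$ is $T$-compressive for all large $T$.
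\end{lemma}

\pf We may decrease $r$ so that the zeros of $b$ are more than $2r$ apart. Every $x$ then falls under one of the two cases, and the last assertion follows from the first. By time reversal, we need only treat $\tau\ge t$.

We first transfer (\ref{observe}) to a characteristic $X$. Let $S_0$ be the integral of $G$ along $X$ over a time interval of length $T_0$. During this interval $X$ moves by at most $\|b\|_{L^\infty}S_0+T_0\epsilon$, so
$$\rho T_0\le S_0+T_0\Gamma\big(\|b\|_{L^\infty}S_0+T_0\epsilon\big).$$
If $\eta\le1$, then (\ref{smallError}) gives $T_0\Gamma\epsilon\le\rho/2$, and hence $S_0\ge\rho'T_0$. It follows that
\begin{equation}\label{along}
\int_{t_1}^{t_2}G(\tau,X(\tau))\,d\tau\ge\rho'(t_2-t_1-T_0),\qquad t_1\le t_2 .
\end{equation}

The point $x$ lies in an arc between consecutive sources, and this arc contains exactly one sink $x_0$. Let $B$ be the arc with the $r/2$-neighborhoods of its endpoints removed. There is $\beta>0$ such that $(y-x_0)b(y)\le-\beta(y-x_0)^2$ for $y\in B$. As long as $X=X(\tau;t,x)$ lies in $B$, the functions $D_\pm=\max\{\pm(X-x_0),0\}$ satisfy $D_\pm'\le-\beta GD_\pm+\epsilon$ almost everywhere. By (\ref{along}),
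$$D_\pm(\tau)\le D_\pm(t)\exp\left(-\beta\int_t^\tau G\right)+\epsilon\left(T_0+\frac1{\beta\rho'}\right).$$
The last term is at most $C_1\eta/(1+\Gamma/\rho')$, where $C_1$, like $C_2$ below, depends only on $b$ and $r$. For small $\eta$ it is less than $r/2$, so $X$ never leaves $B$. After a delay which is independent of $(t,x)$, we have $|X-x_0|\le2C_1\eta/(1+\Gamma/\rho')$. From then on, if $\eta$ is small,
$$V_x=b'G+bG_x+e_x\le-\tfrac12\beta G+C_2\eta\rho'$$
along $X$. We take $C_2\eta\le\beta/4$ and integrate, using (\ref{along}). This gives the bound with $c=\beta\rho'/4$.\epf

\subsection{Estimates}

We now use dispersion to verify (\ref{observe}). We fix the exponents
$$\sigma=d+1,\qquad\theta=\frac1{4p},\qquad s=16p\sigma .$$

\begin{lemma}\label{averageLemma}
Assume {\bf(H1)}--{\bf(H3)}, and let $c_0,C_0>0$. If $\lambda>0$ is small enough, then every mean-zero bounded solution with
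$$\|u(t)\|_0\ge c_0\lambda,\qquad\|u(t)\|_\sigma\le C_0\lambda^{1-\theta}\qquad\text{for all }t\in\R$$
has a gate, and its velocity is $T$-compressive for all large $T$.
\end{lemma}

\pf Let $T_0=\lambda^{-3\theta}$. Fix $t$, and let $\ell(\tau)=e^{-\tau L}u(t)$. By the Duhamel formula, for $0\le\tau\le T_0$,
$$\|u(t+\tau)-\ell(\tau)\|_{L^\infty}\le CT_0\sup_{t'}\|u(t')\|_2^p\le C\lambda^{p(1-\theta)-3\theta}=o(\lambda).$$
We expand $\ell(\tau,x)^2$ as a double Fourier series and average over $0\le\tau\le T_0$. The diagonal terms contribute $\|u(t)\|_0^2/2\pi$, at every $x$. By {\bf(H2)}, the others contribute at most
$$\frac2{T_0}\sum_{k\ne l}\frac{|\hat u(t,k)|\,|\hat u(t,l)|}{|\omega(k)-\omega(l)|}\le\frac C{T_0}\|u(t)\|_\sigma^2\le C\lambda^{2+\theta}.$$
In the same way, since $\hat u(t,0)=0$, the average of $\ell(\tau,x)$ itself is $O(\lambda^{1+2\theta})$. We conclude that, uniformly in $(t,x)$,
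\begin{equation}\label{averages}
\frac1{T_0}\int_t^{t+T_0}u(\tau,x)^2\,d\tau\ge c\lambda^2,\qquad\frac1{T_0}\int_t^{t+T_0}u(\tau,x)\,d\tau=o(\lambda).
\end{equation}

By {\bf(H3)}, $V=bG+e$, where $G=pu^{p-1}\ge0$ and $e=u^pq_1(x,u)$ with $q_1$ smooth. By (\ref{averages}) and H\"older's inequality, (\ref{observe}) holds with $\rho=c\lambda^{p-1}$. In the notation of Lemma \ref{flowLemma},
$$\Gamma\le C\lambda^{(p-1)(1-\theta)},\qquad\epsilon\le C\lambda^{p(1-\theta)}.$$
Thus $T_0\Gamma\to0$ as $\lambda\to0$, so $\rho'$ is comparable to $\lambda^{p-1}$, and $T_0\le1/\rho'$. The left-hand side of (\ref{smallError}) is then at most $C\lambda^{1-(2p-1)\theta}\le C\lambda^{1/2}$.

Fix an arc $I$ on whose closure $b>0$, and let $r$ be its distance from the zeros of $b$. For small $\lambda$, Lemma \ref{flowLemma} gives compressivity and {\bf(G2)}. Since $V=u^{p-1}(pb+uq_1)$, condition {\bf(G1)} holds with $x_1$ a point where $b$ attains its minimum. Finally, (\ref{averages}) shows that $u(\cdot,x)$ is not constant for any $x$, and this gives {\bf(G3)}.\epf

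\subsection{Completion of the example}

Write $L=\partial_xK$, where $K$ has symbol $\omega(k)/k$ for $k\ne0$. Let $F(x,u)=\int_0^uf(x,y)\,dy$. Equation (\ref{main}) is the Hamiltonian equation $u_t=-\partial_x\nabla H(u)$ for the conserved energy
$$H(u)=\int_\T\tfrac12uKu+F(x,u)\,dx .$$
Define $[u]\ge0$ by $[u]^2=|\int uKu\,dx|$. By {\bf(H1)} and {\bf(H2)}, the quadratic part of $H$ is definite, and
\begin{equation}\label{energyNorm}
c\|u\|_{-\sigma}\le[u]\le C\|u\|_0
\end{equation}
for all $u$ of mean zero. We can now prove the main result.

\begin{theorem}\label{smallTheorem}
Let $L$ satisfy {\bf(H1)} and {\bf(H2)}. Let $f$ satisfy {\bf(H3)} and lie outside the negligible set $\cZ_L$. Let $s=16p(d+1)$. There exists $\varepsilon_0\in(0,1)$ such that, if $0<\varepsilon\le\varepsilon_0$, and if $u_0\in H^s$ has mean zero and satisfies $0<\|u_0\|_0\le\varepsilon$, then the solution of (\ref{main}) with data $u_0$ satisfies
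$$\sup_{0\le t<T^*}\|u(t)\|_s>\frac1\varepsilon .$$
\end{theorem}

\pf Suppose that $\|u(t)\|_s\le1/\varepsilon$ on $[0,T^*)$. Then $T^*=\infty$. Let $\lambda=[u_0]$, so that $0<\lambda\le C\varepsilon$ and $\|u(t)\|_s\le C/\lambda$. Let $\vartheta=2\sigma/(s+\sigma)$, and note that $\vartheta\le\theta/2$. As long as $[u(t)]\le2\lambda$, interpolation and (\ref{energyNorm}) give
\begin{equation}\label{interpolated}
\|u(t)\|_\sigma\le\|u(t)\|_{-\sigma}^{1-\vartheta}\|u(t)\|_s^{\vartheta}\le C_0\lambda^{1-\theta}.
\end{equation}
In that case $|\int F\,dx|\le C\lambda^{(p+1)(1-\theta)}=o(\lambda^2)$, and conservation of $H$ gives $[u(t)]=\lambda(1+o(1))$. By continuity, if $\varepsilon_0$ is small, then $\lambda/2\le[u(t)]\le2\lambda$ for all $t\ge0$. So (\ref{interpolated}) holds for all $t\ge0$, and $\|u(t)\|_0\ge c_0\lambda$ by (\ref{energyNorm}). The constants $c_0$ and $C_0$ do not depend on $u_0$ or $\varepsilon$.

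Along a sequence $t_j\to\infty$, the translates $u(\cdot+t_j)$ converge in $H^{s-1}$, locally uniformly in time. The limit is a bounded solution which satisfies the hypotheses of Lemma \ref{averageLemma}. That lemma shows that $f\in\cZ_L$, contrary to our assumption.\epf

\begin{cor}\label{structuresCor}
Under the hypotheses of Theorem \ref{smallTheorem}, zero is the only mean-zero solution with $\|u(t)\|_s\le\varepsilon_0$ for all $t\ge0$. In particular, among functions of mean zero, this ball contains no nontrivial stationary, periodic, quasi-periodic or almost periodic solution, and no nonempty invariant set other than $\{0\}$.
\end{cor}

\begin{remark}
The statement made about (\ref{randomFlux}) follows by taking $f_0=u^3\sin x$ and $\varphi=u^4$. More generally, we may take any $f_0$ satisfying {\bf(H3)} and $\varphi=u^n$, with $n>p$ as large as we please. Thus no condition on finitely many Taylor coefficients of such a flux, a twist condition for example, can guarantee the existence of a small periodic orbit.
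\end{remark}

\section{The short pulse equation}\label{section:pulse}

We now take $L=\kappa\partial_x^{-1}$, with $\kappa=\pm1$. For mean-zero $u$, equation (\ref{main}) becomes
\begin{equation}\label{pulse}
u_{xt}+\kappa u+\partial_x^2[f(x,u)]=0 .
\end{equation}
The case $\kappa=-1$, $f=-u^3/6$ is the short pulse equation of Sch\"afer and Wayne \cite{SW}. Because (\ref{pulse}) is local, we can replace the averaging argument of Lemma \ref{averageLemma} by unique continuation, and this allows us to treat large solutions.

\begin{theorem}\label{pulseTheorem}
Let $f(x,u)=b(x)q(x,u)$, where $b$ is alternating, $q$ is smooth, and $q_u>0$ for $u\ne0$. Suppose that $f$ lies outside the negligible set $\cZ_L$. Given a solution with nonzero, mean-zero data in $C^\infty(\T)$, let
$$\Lambda=\sup_{0\le t<T^*}\|u_x(t)\|_{L^\infty}.$$
\begin{itemize}
\item[(i)] If $q=O(u^5)$ as $u\to0$, then $\Lambda=\infty$ for every such solution.
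\item[(ii)] If $q=O(u^3)$ as $u\to0$, then there is $\Lambda_0>0$, depending only on $f$, such that $\Lambda>\Lambda_0$ for every such solution.
\end{itemize}
\end{theorem}

For instance, with $S$ as in (\ref{randomFlux}) and with a small constant $c>0$, part (i) applies almost surely to $f=(u^5+cu^6e^{-u^2}S(x,u))\sin x$. To see this, take $\varphi=u^6e^{-u^2}\sin x$.

\medskip
\pf Let $p=5$ in case (i) and $p=3$ in case (ii). We suppose that $\Lambda<\infty$, and in case (ii) that $\Lambda\le\Lambda_0$, where $\Lambda_0\le1$ is small. Then $|u|\le\pi\Lambda$, so $T^*=\infty$. With $v=\partial_x^{-1}u$, the equation reads $u_t+\kappa v+\partial_x[f(x,u)]=0$, so $u$ is Lipschitz on $[0,\infty)\times\T$. Let $\Omega$ be the set of locally uniform limits of translates $u(\cdot+t_j)$ with $t_j\to\infty$. It is nonempty, compact, and invariant under time translation. Its elements are Lipschitz, have mean zero and slope at most $\Lambda$, and solve the equation almost everywhere on $\R\times\T$. In case (ii), the constants $C$ in Steps 1 and 2 depend only on $f$.

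\emph{Step 1: $0\notin\Omega$.} From $\int u^4\,dx=-3\int u^2u_xv\,dx$ we obtain
\begin{equation}\label{GN}
\int_\T u^4\,dx\le9\Lambda^2\|v\|_0^2 .
\end{equation}
The energy is $H=-\frac\kappa2\|v\|_0^2+\int F\,dx$, and (\ref{GN}) gives
$$\left|\int F\,dx\right|\le C\Lambda^2\|u\|_{L^\infty}^{p-3}\|v\|_0^2 .$$
In either case, then, there is $\eta>0$ such that $H(u(t))\ne0$ whenever $0<\|u(t)\|_{L^\infty}\le\eta$. If $0\in\Omega$, then $\|u(t)\|_{L^\infty}$ takes such a value at some time, by continuity. But $H(u(t_j))\to0$ along a sequence as well, and this contradicts conservation of energy.

\emph{Step 2: no element of $\Omega$ vanishes on a line $\R\times\{x\}$.} Suppose the contrary. The elements which vanish on that line form a compact invariant set. By the Krylov-Bogolyubov theorem, this set carries an invariant probability measure. In this step, $u$ denotes an element of the set, and $\E$ denotes the average with respect to the measure and over $0\le t\le1$.

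Let $x_0$ be any point with $\E u^2(x_0)=0$. By invariance, almost every $u$ vanishes on $\R\times\{x_0\}$. We integrate the equation over $[t_1,t_2]\times[x_0,x_0+y]$, divide by $y$, and let $y\to0$. Since $u=O(y)$ and $f=O(y^3)$, we find that $v$ also vanishes on $\R\times\{x_0\}$. Multiplying the equation by $u$ gives
$$\partial_t\left(\tfrac12u^2\right)+\partial_x\left[\tfrac\kappa2v^2+uf-F\right]+F_x(x,u)=0,$$
where $F_x$ is the derivative of $F$ in its first argument. We integrate from $x_0$ to $x_0+y$ and apply $\E$. The first term drops out by invariance, so
\begin{equation}\label{flux}
\E v^2(x_0+y)\le C\,\E u^{p+1}(x_0+y)+C\int_{x_0}^{x_0+y}\E u^{p+1}\,dx,\qquad y\geq0 .
\end{equation}

If $p=3$, we integrate (\ref{flux}) over a period and use (\ref{GN}), to get $\E\|v\|_0^2\le C\Lambda_0^2\,\E\|v\|_0^2$. For small $\Lambda_0$, almost every $u$ is therefore zero, which contradicts Step 1.

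If $p=5$, let $W(y)=\int_{x_0}^{x_0+y}\E u^4\,dx$ for $0\le y\le1$. Since $\partial_x(u^6)=6u^5u_x$ and $|u|\le\Lambda y$ on $[x_0,x_0+y]$, we have $\E u^6(x_0+y)\le6\Lambda^2yW(y)$. Then (\ref{flux}) gives $\E v^2(x_0+y)\le CyW(y)$. Integration by parts and the Cauchy-Schwarz inequality yield
$$W(y)=\E(u^3v)(x_0+y)-3\int_{x_0}^{x_0+y}\E(u^2u_xv)\,dx\le CyW(y).$$
Hence $\E u^2=0$ on $[x_0,x_0+y_0]$, where $y_0>0$ is independent of $x_0$. After finitely many repetitions we find that almost every $u$ is zero, again contradicting Step 1.

\emph{Step 3: compression.} We return to the original solution. Its velocity is $V=bG$, with $G=q_u(x,u)\ge0$. We claim that (\ref{observe}) holds for all $t\ge0$ and all $x$, for some $\rho$ and $T_0$. Otherwise there are $t_j\ge0$ and $x_j$ with
$$\int_{t_j}^{t_j+2j}G(\tau,x_j)\,d\tau\le\frac1j .$$
A subsequence of $u(\cdot+t_j+j)$ then converges to an element of $\Omega$ which vanishes on a line, and Step 2 excludes this. We extend $G$ evenly to $t<0$, so that (\ref{observe}) holds on $\R\times\T$ with $2T_0$ and $\rho/2$. Lemma \ref{flowLemma} now applies, with $e=0$, for every $r>0$. We fix $r$ less than half the distance between any two zeros of $b$.

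\emph{Step 4: every derivative $\partial_x^mu$ is bounded for $t\ge0$.} Let $m\ge2$, assume this for the lower derivatives, and let $z=\partial_x^mu$. By (\ref{chain}), the function $z_t+Vz_x+(m+1)V_xz=-R_m-\kappa\partial_x^{m-1}u$ is bounded. With $X=X(\tau;t,x)$ and $J=J(\tau;t,x)$, this says that
\begin{equation}\label{ode}
\left|\partial_\tau\big(J^{m+1}z(\tau,X)\big)\right|\le CJ^{m+1},\qquad\tau\geq0 .
\end{equation}
If $x$ is at distance more than $r$ from the sinks, we integrate (\ref{ode}) from $0$ to $t$ and get $|z(t,x)|\le C$. If $x$ is at distance more than $r$ from the sources, we fix $t$ and let $\tau\to\infty$. By (\ref{ode}), $J^{m+1}z(\tau,X)$ converges uniformly to a continuous function $z_\infty(x)$, and $|z(t,x)-z_\infty(x)|\le C$. If $z_\infty$ had no zero on some interval $[x',x'']$, then
$$\Big[\partial_x^{m-1}u(\tau,X(\tau;t,x))\Big]_{x=x'}^{x=x''}=\int_{x'}^{x''}J^{-m}\big(z_\infty+o(1)\big)\,dx$$
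would be unbounded as $\tau\to\infty$. So $z_\infty\equiv0$, and $|z(t,x)|\le C$ in this case too.

\emph{Step 5: conclusion.} By Step 4, any $\tilde u\in\Omega$ is a bounded solution. It inherits (\ref{observe}), so Lemma \ref{flowLemma} applies to its velocity for every $r$. It is not stationary, since a stationary solution of mean zero vanishes on a line. Hence $\tilde u_t\ne0$ at some point $(t,x)$ with $b(x)\ne0$. A small arc around $x$ is a gate, with $x_1$ any zero of $b$. Thus $f\in\cZ_L$, which is a contradiction.\epf

\section{Discussion}\label{section:discussion}

We have found a class of Hamiltonian equations for which the analogue of scattering proposed in \cite{AW} holds in full: there is one amplitude threshold, and it excludes coherent structures of all types and all frequencies. The solutions cannot decay, and instead they leave every small ball by developing fine scales. The role of dispersion differs from that in \cite{AW}. Here it must be strong enough to separate the frequencies, but too weak to carry short waves across a zero of the velocity.

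Our results have two limitations. First, they are generic. We do not know whether a particular flux such as $u^3\sin x$ belongs to $\cZ_L$, and the proof gives no bound for the time at which a solution leaves the ball. Second, we do not know whether the growth in Theorems \ref{smallTheorem} and \ref{pulseTheorem} always ends in a singularity at a finite time. We have also made no effort to lower the exponent $s$.

If $b$ has no zeros, then the characteristics of small solutions circulate around $\T$. In that case we expect methods such as those of \cite{BBHM} to give Cantor families of periodic solutions under the usual nondegeneracy conditions. The sign of $b$ would then decide whether a generic equation has small coherent structures. For quadratic fluxes, and for the water wave problem with vorticity studied in \cite{LMMT}, the velocity oscillates in sign and only its averaged effect is compressive. Lemmas \ref{smoothLemma} and \ref{weightedLemma} allow such velocities, but Proposition \ref{rangeProp} would have to be extended to characteristics which pass the same point many times.

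\begin{thebibliography}{99}

\bibitem{AM} A. Abbondandolo and P. Majer, A non-squeezing theorem for convex symplectic images of the Hilbert ball, \emph{Calc. Var. Partial Differential Equations} 54 (2015).

\bibitem{AW} D.M. Ambrose and J.D. Wright, Nonexistence of small doubly periodic solutions for dispersive equations, \emph{Anal. PDE} 9 (2016).

\bibitem{BBHM} P. Baldi, M. Berti, E. Haus and R. Montalto, Time quasi-periodic gravity water waves in finite depth, \emph{Invent. Math.} 214 (2018).

\bibitem{BBM} P. Baldi, M. Berti and R. Montalto, KAM for autonomous quasi-linear perturbations of KdV, \emph{Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 33 (2016).

\bibitem{BGR} J. Bernier, B. Gr\'ebert and T. Robert, Infinite dimensional invariant tori for nonlinear Schr\"odinger equations, arXiv:2412.11845.

\bibitem{bernierProcesi} J. Bernier and M. Procesi, Lagrangian invariant tori for completely resonant nonlinear Schr\"odinger equations, arXiv:2610.26044.

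\bibitem{chen} X. Chen, Infinite cascades for the defocusing cubic half-wave equation on the torus, arXiv:2609.24930.

\bibitem{CSR} Y. Colin de Verdi\`ere and L. Saint-Raymond, Attractors for two-dimensional waves with homogeneous Hamiltonians of degree 0, \emph{Comm. Pure Appl. Math.} 73 (2020).

\bibitem{CKSTT} J. Colliander, M. Keel, G. Staffilani, H. Takaoka and T. Tao, Transfer of energy to high frequencies in the cubic defocusing nonlinear Schr\"odinger equation, \emph{Invent. Math.} 181 (2010).

\bibitem{craigWayne} W. Craig and C.E. Wayne, Newton's method and periodic solutions of nonlinear wave equations, \emph{Comm. Pure Appl. Math.} 46 (1993).

\bibitem{DZ} S. Dyatlov and M. Zworski, Microlocal analysis of forced waves, \emph{Pure Appl. Anal.} 1 (2019).

\bibitem{FP} C. Foias and G. Prodi, Sur le comportement global des solutions non-stationnaires des \'equations de Navier-Stokes en dimension 2, \emph{Rend. Sem. Mat. Univ. Padova} 39 (1967).

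\bibitem{GG} P. G\'erard and S. Grellier, The cubic Szeg\H{o} equation and Hankel operators, \emph{Ast\'erisque} 389 (2017).

\bibitem{GGSZ} O.M.L. Gomide, M. Guardia, T.M. Seara and C. Zeng, On small breathers of nonlinear Klein-Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} 240 (2025).

\bibitem{HSY} B.R. Hunt, T. Sauer and J.A. Yorke, Prevalence: a translation-invariant ``almost every'' on infinite-dimensional spaces, \emph{Bull. Amer. Math. Soc.} 27 (1992).

\bibitem{hur} V.M. Hur, Wave breaking in the Whitham equation, \emph{Adv. Math.} 317 (2017).

\bibitem{IPT} G. Iooss, P.I. Plotnikov and J.F. Toland, Standing waves on an infinitely deep perfect fluid under gravity, \emph{Arch. Ration. Mech. Anal.} 177 (2005).

\bibitem{kato} T. Kato, The Cauchy problem for quasi-linear symmetric hyperbolic systems, \emph{Arch. Ration. Mech. Anal.} 58 (1975).

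\bibitem{kellerTing} J.B. Keller and L. Ting, Periodic vibrations of systems governed by nonlinear partial differential equations, \emph{Comm. Pure Appl. Math.} 19 (1966).

\bibitem{KSW} C. Klein, J.-C. Saut and Y. Wang, On the modified fractional Korteweg-de Vries and related equations, arXiv:2010.05081.

\bibitem{kuksin} S.B. Kuksin, Hamiltonian perturbations of infinite-dimensional linear systems with an imaginary spectrum, \emph{Funct. Anal. Appl.} 21 (1987).

\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina, Transfer of energy for pure-gravity water waves with constant vorticity, arXiv:2604.08343.

\bibitem{lax} P.D. Lax, Development of singularities of solutions of nonlinear hyperbolic partial differential equations, \emph{J. Math. Phys.} 5 (1964).

\bibitem{mane} R. Ma\~n\'e, Quasi-Anosov diffeomorphisms and hyperbolic manifolds, \emph{Trans. Amer. Math. Soc.} 229 (1977).

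\bibitem{MM} A. Maspero and F. Murgante, One dimensional energy cascades in a fractional quasilinear NLS, arXiv:2408.01097.

\bibitem{melrose} R.B. Melrose, Spectral and scattering theory for the Laplacian on asymptotically Euclidian spaces, in \emph{Spectral and Scattering Theory}, Dekker, 1994.

\bibitem{okamoto} M. Okamoto, Large time asymptotics of solutions to the short-pulse equation, arXiv:1612.07869.

\bibitem{sautWang} J.-C. Saut and Y. Wang, Long time behavior of the fractional Korteweg-de Vries equation with cubic nonlinearity, arXiv:2003.05910.

\bibitem{SW} T. Sch\"afer and C.E. Wayne, Propagation of ultra-short optical pulses in cubic nonlinear media, \emph{Phys. D} 196 (2004).

\bibitem{sigal} I.M. Sigal, Non-linear wave and Schr\"odinger equations. I. Instability of periodic and quasiperiodic solutions, \emph{Comm. Math. Phys.} 153 (1993).

\bibitem{smale} S. Smale, An infinite dimensional version of Sard's theorem, \emph{Amer. J. Math.} 87 (1965).

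\bibitem{vasy} A. Vasy, Microlocal analysis of asymptotically hyperbolic and Kerr-de Sitter spaces, \emph{Invent. Math.} 194 (2013).

\bibitem{weinstein} A. Weinstein, Normal modes for nonlinear Hamiltonian systems, \emph{Invent. Math.} 20 (1973).

\end{thebibliography}

\end{document}
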